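\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=3cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ma}{\mathbb R^{N\times n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cM}{\mathcal M}
\newcommand{\data}{\textnormal{\texttt{data}}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Osc}{Osc}

\title[Sharp regularity for $\omega$-minima]{Sharp differentiability and singular set estimates for the $\omega$-minima of $\varphi$-functionals}
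\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J47, 35J70}
\keywords{$\omega$-minima, Orlicz growth, fractional differentiability, singular set, null Lagrangians}

\begin{document}

\begin{abstract}
We find the optimal order of fractional differentiability for $\omega$-minima of convex integrals with $\varphi$-growth. For integrands $f(x,Du)$ we prove that the singular set has codimension larger than two, whatever the H\"older exponents of the coefficients and of $\omega$. We also show that codimension two is optimal, already for minimizers of smooth, uniformly convex, autonomous integrals.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the functionals
\[
\mathcal F(w,\Omega):=\int_\Omega f(x,w,Dw)\,dx,\qquad \mathcal G(w,\Omega):=\int_\Omega g(x,Dw)\,dx,
\]
defined for $w\in W^{1,\varphi}(\Omega,\R^N)$, with $\Omega\subset\R^n$ open, $n\ge2$ and $N\ge1$. The integrands are convex in the gradient and grow like an $N$-function $\varphi$; the hypotheses are listed in Section \ref{assec}. Given a nondecreasing $\omega\colon[0,\infty)\to[0,\infty)$, a map $u\in W^{1,\varphi}(\Omega,\R^N)$ is an \emph{$\omega$-minimizer} of $\mathcal F$ if
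\[
\mathcal F(u,B_r)\le(1+\omega(r))\,\mathcal F(w,B_r)
\]
whenever $B_r\Subset\Omega$, $r\le1$ and $w\in u+W_0^{1,\varphi}(B_r,\R^N)$, and likewise for $\mathcal G$. The notion goes back to Almgren \cite{A} and Anzellotti \cite{An}.

Suppose that the coefficients are $\alpha$-H\"older continuous and that $\omega(r)\le Lr^\gamma$, and let $V_\varphi(z):=(\varphi'(|z|)/|z|)^{1/2}z$. For autonomous integrals of power growth, Kristensen and Mingione \cite{KM1} showed that $V_\varphi(Du)$ has fractional derivatives of any order below $\gamma/(2+\gamma)$. De Filippis \cite[Theorem 1]{DF} treated $\mathcal G$, reached the exponent
\[
\min\Big\{\alpha,\frac{\gamma}{2+\gamma},\frac{\gamma(1+\alpha)}{2(1+\gamma)}\Big\},
\]
and left its optimality open. The optimal exponent turns out to be $\min\{\alpha,\gamma/2\}$.

\begin{theorem}\label{frac}
Let $u$ be an $\omega$-minimizer of $\mathcal G$ under assumption \eqref{assg}, with arbitrary nondecreasing $\omega$ and $\tilde\omega$. If $B_{2R}\Subset\Omega$, $R\le1$ and $0<|h|\le R/2$, then
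\begin{equation}\label{res}
\int_{B_R}|\tau_hV_\varphi(Du)|^2\,dx\le c(\data)\Big(\omega(|h|)+\tilde\omega(|h|)^2+\frac{|h|^2}{R^2}\Big)\int_{B_{2R}}\varphi(|Du|)\,dx.
\end{equation}
In particular, let $\tilde\omega(r)\le r^\alpha$ and $\omega(r)\le Lr^\gamma$ with $\alpha\in(0,1]$, $\gamma>0$, and set $\sigma:=\min\{\alpha,\gamma/2\}$. Then
\[
V_\varphi(Du)\in W^{\delta,2}_{\rm loc}(\Omega,\Ma)\cap L^{\frac{2n}{n-2\delta}}_{\rm loc}(\Omega,\Ma)\quad\text{for all }\delta\in(0,\sigma),
\]
and $V_\varphi(Du)\in W^{1,2}_{\rm loc}$ if $\sigma=1$. If $\sigma<1$, then for all $\varphi,n,N$ there is an example with $V_\varphi(Du)\notin W^{\sigma,2}_{\rm loc}$.
\end{theorem}

The \emph{singular set} $\Sigma_u$ consists of the points of $\Omega$ having no neighbourhood in which $Du$ is H\"older continuous. For minimizers of smooth, uniformly convex, autonomous integrals, the bound $\dimH\Sigma_u<n-2$ is classical, see \cite{G,MS}. With H\"older data, the known bounds come from fractional differentiability and degenerate with the exponents. Mingione \cite{M} obtained $n-2\alpha$ for systems $\dv a(x,Du)=0$. For minimizers of $\mathcal F$ with $p$-growth, Kristensen and Mingione \cite{KM2} obtained $n-\min\{\alpha,p_1-p\}$, where $p_1>p$ is Gehring's exponent. See \cite{KM1} for $\omega$-minima, and \cite{DKMS} for the recent extension to quasiconvex integrals. For systems, the dependence on $\alpha$ has been believed to be structural \cite[Section 6.3]{Be}.

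When $f$ depends on $Du$ only through $|Du|$, \cite[Theorem 2 and Section 6]{DF} gives $\dimH\Sigma_u<n-s_0$, where $\varphi(t)\gtrsim t^{s_0}$ for $t\ge1$. We obtain a bound independent of $\alpha$ and $\gamma$ without this structure.

\begin{theorem}\label{reg}
Let $u$ be an $\omega$-minimizer of $\mathcal F$ under assumptions \eqref{assf}, \eqref{om} and one of \eqref{deg}, \eqref{nondeg}. There is $\delta_0=\delta_0(\data)>0$, independent of $\alpha$ and $\gamma$, such that
\[
\dimH\Sigma_u\le n-\min\{2,s_0\}-\delta_0 .
\]
If $f=f(x,z)$, then $\dimH\Sigma_u\le n-2-\delta_0$ for every $\varphi$. A negative bound means that $\Sigma_u=\emptyset$.
\end{theorem}

Conditions \eqref{deg} and \eqref{nondeg} only concern $f$ near $z=0$, and the integrands of \cite[Theorem 2]{DF} satisfy \eqref{deg}. As in \cite{DF}, we assume a uniform H\"older condition on $\partial^2f$, whereas \cite{DKMS}, for instance, needs only its continuity.

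The singular minimizers of \v Sver\'ak and Yan \cite{SY} and of Mooney and Savin \cite{MS} yield singular sets of dimension $n-3$. To our knowledge, nothing larger was known for uniformly convex integrals; see \cite{BS} for a recent account and \cite{GT} for a planar polyconvex example. The next theorem closes the gap between $n-3$ and $n-2$.

\begin{theorem}\label{ex}
Let $n\ge3$ and $n-3<d<n-2$. There are $N\in\mathbb N$, a bounded open set $\Omega\subset\R^n$, an integrand $g\in C^\infty(\Ma)$ with $\nu\,\mathrm{Id}\le\partial^2g\le L\,\mathrm{Id}$ for some $\nu,L>0$, and a Lipschitz minimizer $u$ of $\int_\Omega g(Dw)\,dx$ such that
\[
\dimH\Sigma_u=d .
\]
For every $\varphi$, such a minimizer also exists for an autonomous integrand that satisfies \eqref{assf} and \eqref{deg}, and equals $\varphi(|z|)$ outside a compact subset of $\Ma\setminus\{0\}$.
\end{theorem}

Thus the number $2$ in Theorem \ref{reg} cannot be increased, and for $s_0>2$ the bound $n-s_0$ of \cite{DF} fails without the radial structure. Two questions are not settled here. When $s_0<2$ and $f$ depends on $u$, we do not know whether $n-s_0$ is optimal. Also, $N$ depends on $d$ in Theorem \ref{ex}, so the best bound for a fixed $N$ remains open.

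Sections \ref{assec} and \ref{pre} contain the assumptions and some tools, and Section \ref{basic} the first consequences of $\omega$-minimality. The three theorems are proved in Sections \ref{te1}, \ref{te2} and \ref{te3}.

\section{Notation and main assumptions}\label{assec}

We write $\data:=(n,N,\nu,L,c_\varphi)$ and $V:=V_\varphi$. The symbol $\partial$ denotes differentiation in the gradient variable. For a map $G$ and a ball $B$, we set
\[
\tau_hG(x):=G(x+h)-G(x),\qquad (G)_B:=\fint_BG\,dx,\qquad \Osc(G;B):=\fint_B|G-(G)_B|^2\,dx.
\]

\subsection{$N$-functions}
Throughout, $\varphi\in C^1([0,\infty))\cap C^2((0,\infty))$ and $\varphi(0)=\varphi'(0)=0$. For some $\vartheta\in(0,1]$ and all $t>0$, $|s|<t/2$, we assume
\begin{equation}\label{phi}
0<c_\varphi^{-1}\varphi'(t)\le t\varphi''(t)\le c_\varphi\varphi'(t),\qquad |\varphi''(t+s)-\varphi''(t)|\le L\varphi''(t)(|s|/t)^\vartheta .
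\end{equation}
We fix any $s_0>1$ with $\inf_{t\ge1}\varphi(t)/t^{s_0}>0$. For $a\ge0$, the shifted function $\varphi_a$ is defined by $\varphi_a(0)=0$ and $\varphi_a'(t)=t\varphi'(a+t)/(a+t)$.

\subsection{Variational setting}
Our basic condition on a function $g_0$ of the gradient alone is
\begin{equation}\label{g0}
\begin{cases}
g_0\in C^1(\Ma)\cap C^2(\Ma\setminus\{0\}),\qquad \nu\varphi(|z|)\le g_0(z)\le L\varphi(|z|),\\
\nu\varphi''(|z|)|\xi|^2\le\langle\partial^2g_0(z)\xi,\xi\rangle\le L\varphi''(|z|)|\xi|^2 .
\end{cases}
\end{equation}
The integrands $g$ and $f$ are Carath\'eodory functions. On $g$ we impose
\begin{equation}\label{assg}
g(x,\cdot)\text{ satisfies \eqref{g0}},\qquad|\partial g(x_1,z)-\partial g(x_2,z)|\le L\tilde\omega(|x_1-x_2|)\varphi'(|z|).
\end{equation}
On $f$ we impose, for some $\alpha\in(0,1]$ and $\mu\in\{0,1\}$,
\begin{equation}\label{assf}
\begin{cases}
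f(x,v,\cdot)\text{ satisfies \eqref{g0}},\\
|f(x_1,v_1,z)-f(x_2,v_2,z)|\le L\min\{1,|x_1-x_2|+|v_1-v_2|\}^\alpha\varphi(|z|),\\
|\partial^2f(x,v,z+\xi)-\partial^2f(x,v,z)|\le L\varphi''(\mu+|z|)\big(\frac{|\xi|}{\mu+|z|}\big)^\vartheta\ \text{ if }|\xi|<\frac{\mu+|z|}2 .
\end{cases}
\end{equation}
Near the origin, $f$ is either asymptotically radial,
\begin{equation}\label{deg}
\mu=0,\qquad|f(x,v,z_1)-f(x,v,z_2)|\le\varrho(t)\varphi(t)\ \text{ if }|z_1|=|z_2|=t,\qquad\lim_{t\to0}\varrho(t)=0,
\end{equation}
or nondegenerate,
\begin{equation}\label{nondeg}
\mu=1,\qquad f(x,v,\cdot)\in C^2(\Ma),\qquad c_\varphi^{-1}\le\varphi''(t)/\varphi''(1)\le c_\varphi\ \text{ for }0<t\le1 .
\end{equation}
In \eqref{deg} we may take $\varrho$ nondecreasing and bounded by $L$.

\subsection{$\omega$-minima}
When dealing with $\mathcal F$ we assume
\begin{equation}\label{om}
\omega(r)\le Lr^\gamma\quad\text{for }0<r\le1\text{ and some }\gamma>0 .
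\end{equation}
To an $\omega$-minimizer $u$ we attach $\bV:=V(Du)$ and
\[
E(x,r):=\Osc(\bV;B_r(x)),\qquad\Phi(x,r):=\varphi(\mu)+\fint_{B_r(x)}|\bV|^2\,dy .
\]
We also set $\dd(x,r):=r$ if $f$ is independent of $v$, and $\dd(x,r):=r(1+\Phi(x,r))^{1/s_0}$ otherwise.

\section{Preliminary results}\label{pre}

\subsection{On $N$-functions}
The following facts are standard, see \cite{DE,DSV}; all constants depend on $\data$. We have $|V(z)|^2\sim\varphi(|z|)\sim|z|\varphi'(|z|)\sim|z|^2\varphi''(|z|)$, and $V$ is a homeomorphism with locally H\"older continuous inverse. If $g_0$ satisfies \eqref{g0} and $A=\partial g_0$, then $A(0)=0$ and
\begin{equation}\label{eqv}
\begin{aligned}
|V(z_1)-V(z_0)|^2&\sim\varphi''(|z_0|+|z_1|)|z_1-z_0|^2\sim\varphi_{|z_0|}(|z_1-z_0|)\\
&\sim(A(z_1)-A(z_0))\cdot(z_1-z_0)\\
&\sim g_0(z_1)-g_0(z_0)-A(z_0)\cdot(z_1-z_0),\\
|A(z_1)-A(z_0)|&\le c\varphi''(|z_0|+|z_1|)|z_1-z_0|\sim\varphi'_{|z_0|}(|z_1-z_0|).
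\end{aligned}
\end{equation}
In particular,
\begin{gather}
\varphi'(|z_0|+|z_1|)|z_1-z_0|\le c\,(|V(z_0)|+|V(z_1)|)\,|V(z_1)-V(z_0)|,\label{prod}\\
|V(z_0)|+|V(z_1)|\le c|V(z_1)-V(z_0)|\quad\text{if }|z_0|\le|z_1|/2.\label{far}
\end{gather}
Since $t\varphi_a''(t)/\varphi_a'(t)\in[c_\varphi^{-1},c_\varphi]$, the functions $\varphi_a$ are convex and doubling, uniformly in $a$. With $\theta:=1/c_\varphi$ they satisfy
\begin{equation}\label{shift}
\varphi_a(\delta t)\le\delta^{1+\theta}\varphi_a(t)\ \ (0\le\delta\le1),\qquad\varphi_a'(t)s\le c\,(\varphi_a(t)+\varphi_a(s)).
\end{equation}
The next lemma lets us subtract an arbitrary matrix in the Caccioppoli inequality for $V(Du)$, with no monotonicity assumption on $\varphi''$.

\begin{lemma}\label{alg}
Let $g_0$ satisfy \eqref{g0}, $A=\partial g_0$ and $Q\in\Ma$. There is a continuous map $\Theta\colon\Ma\to\Ma$, identically zero if $Q=0$, with $|\Theta(z)||Q|\le c|V(z)-V(Q)|^2$ and
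\begin{multline*}
\big|(A(z_1)-A(z_0))\otimes(z-Q)+(\Theta(z_1)-\Theta(z_0))\otimes Q\big|\\
\le c\big(\Delta|V(z_0)-V(Q)|+\Delta^2+|V(z)-V(z_0)|^2\big)
\end{multline*}
for all $z,z_0,z_1$. Here $\Delta:=|V(z_1)-V(z_0)|$ and $c=c(\data)$.
\end{lemma}

\begin{proof}
Let $\chi(z):=\min\{1,(2-4|z|/|Q|)_+\}$, or $\chi:=0$ if $Q=0$, and put $\Theta:=\chi A$. The bound on $\Theta$ follows from \eqref{far}. Write $A_i=A(z_i)$, $\chi_i=\chi(z_i)$ and $y:=z_0-(1-\chi_0)Q$. The tensor to be estimated equals
\[
(A_1-A_0)\otimes(z-z_0)+(A_1-A_0)\otimes y+(\chi_1-\chi_0)A_1\otimes Q .
\]
By \eqref{eqv} and \eqref{shift}, the first term is at most $c\Delta^2+c|V(z)-V(z_0)|^2$.

For the second, note that $|y|\le5|z_0|$ and $|V(z_0)||y|\le c|z_0||V(z_0)-V(Q)|$. The latter follows from \eqref{far} if $|z_0|\le|Q|/2$; otherwise $y=z_0-Q$ and it follows from \eqref{eqv}. By \eqref{prod} we have $|A_1-A_0||z_0|\le c\Delta(|V(z_0)|+\Delta)$. Hence the second term is at most $c\Delta(|V(z_0)-V(Q)|+\Delta)$.

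The third term vanishes unless $\min\{|z_0|,|z_1|\}\le|Q|/2$. In that case \eqref{far} gives $|V(z_0)|+|V(z_1)|\le c(|V(z_0)-V(Q)|+\Delta)$. The term is at most $c\varphi'(|z_1|)|z_1-z_0|$, and \eqref{prod} concludes the proof.
\end{proof}

For radial integrands we use the estimate of Diening, Stroffolini and Verde \cite{DSV}, in the form given in \cite[Proposition 3.3]{DF}.

\begin{proposition}\label{uhl}
Let $\psi$ satisfy the conditions imposed on $\varphi$, and let $\psi''\sim\varphi''$. If $v$ minimizes $\int_{B_R}\psi(|Dw|)\,dx$ for its boundary values, then
\[
\Osc(V(Dv);B_{\tau R})\le c\tau^{\tilde\nu}\fint_{B_R}\varphi(|Dv|)\,dx\qquad\text{for }0<\tau\le1/2 .
\]
The constants $c,\tilde\nu>0$ depend only on $n$, $N$ and the constants in the hypotheses.
\end{proposition}

\subsection{On iteration and densities}
We use two classical facts, \cite[Lemma 6.1 and Proposition 2.7]{G}.

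\begin{lemma}\label{iter}
{\rm(a)} Let $M\ge0$ be bounded on $[R_0,R_1]$, and suppose that $M(s)\le\frac12M(t)+a(t-s)^{-2}+b$ for $R_0\le s<t\le R_1$, with $a,b\ge0$. Then $M(R_0)\le c\,(a(R_1-R_0)^{-2}+b)$ for an absolute constant $c$.

{\rm(b)} If $G\in L^1_{\rm loc}(\Omega)$ and $s<n$, the set of $x$ with $\limsup_{r\to0}r^{-s}\int_{B_r(x)}|G|\,dy>0$ has Hausdorff dimension at most $s$. It is empty if $s\le0$.
\end{lemma}

\subsection{On convex extensions}
Variants of the following lemma appear in \cite{Gh,MS,SY}.

\begin{lemma}\label{ext}
Let $g_1$ be smooth near a compact set $\mathcal K\subset\R^k$. Assume that $\partial^2g_1>0$ on $\mathcal K$, and that $g_1(Z')>g_1(Z)+\partial g_1(Z)\cdot(Z'-Z)$ for distinct $Z,Z'\in\mathcal K$. Then $g_1$ agrees near $\mathcal K$ with some $g\in C^\infty(\R^k)$ satisfying $\nu\,\mathrm{Id}\le\partial^2g\le L\,\mathrm{Id}$ for some $\nu,L>0$.
\end{lemma}

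\begin{proof}
Use the first assumption for nearby pairs, and the second together with compactness for the others. This gives $\nu>0$ and a bounded open set $O\supset\mathcal K$ such that
\[
g_1(Z')-g_1(Z)-\partial g_1(Z)\cdot(Z'-Z)\ge\nu|Z'-Z|^2\qquad\text{for }Z,Z'\in\overline O .
\]
Let $g_2$ be the supremum of the tangent affine functions of $g_1-\nu|\cdot|^2$ at points of $\overline O$. It is convex and globally Lipschitz, and equals $g_1-\nu|\cdot|^2$ on $O$. Take $\chi\in C_c^\infty(O)$ equal to $1$ near $\mathcal K$ and a mollifier $\rho_\eps$, and set
\[
g:=g_2*\rho_\eps+\chi\,(g_2-g_2*\rho_\eps)+\nu|\cdot|^2 .
\]
The first term is convex with bounded Hessian, and the second tends to $0$ in $C^2$. Hence any small $\eps$ works.
\end{proof}

\section{Basic regularity results}\label{basic}

We begin with a substitute for the Euler--Lagrange system. In it, the scale $r$ is unrelated to the size of the support of the test function.

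\begin{lemma}\label{EL}
Let $u$ be an $\omega$-minimizer of $\mathcal G$ under \eqref{assg}, and let $r,\delta\in(0,1]$. Let $\phi\in W^{1,\varphi}(\Omega,\R^N)$, and suppose that the $2r$-neighbourhood $O$ of its support satisfies $O\Subset\Omega$. Then, with $c=c(\data)$,
\[
\Big|\int\partial g(x,Du)\cdot D\phi\,dx\Big|\le c\delta^\theta\int\varphi_{|Du|}\Big(|D\phi|+\frac{|\phi|}r\Big)dx+\frac{c\,\omega(r)}\delta\int_O\varphi(|Du|)\,dx .
\]
\end{lemma}

\begin{proof}
Cover the support of $\phi$ by balls $B_i\subset O$ of radius $r$ with bounded overlap. Take a subordinate partition of unity $\psi_i$ with $|D\psi_i|\le c/r$. By $\omega$-minimality, $\mathcal G(u\pm\delta\psi_i\phi,B_i)\ge(1-\omega(r))\mathcal G(u,B_i)$. Thus \eqref{eqv} and \eqref{shift} give
\[
-\omega(r)\mathcal G(u,B_i)\le\pm\delta\int\partial g(x,Du)\cdot D(\psi_i\phi)\,dx+c\delta^{1+\theta}\int_{B_i}\varphi_{|Du|}\Big(|D\phi|+\frac{|\phi|}r\Big)dx .
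\]
Sum over $i$ and divide by $\delta$.
\end{proof}

In the rest of this section $u$ is an $\omega$-minimizer of $\mathcal F$ under \eqref{assf} and \eqref{om}, and $B_r=B_r(x_0)\Subset\Omega$ with $r\le1$. We recall the higher integrability results \cite[Lemmas 4.2 and 4.3]{DF}. They use only the growth of the integrands and the bound $\omega\le L$.

\begin{lemma}\label{geh}
Let $\nu\varphi(|z|)\le g_0(z)\le L\varphi(|z|)$, and let $v$ minimize $\int_{B_{r/2}}g_0(Dw)\,dx$ in $u+W_0^{1,\varphi}(B_{r/2},\R^N)$. There are $c,\delta_g>0$, depending on $\data$, such that
\[
\fint_{B_{r/2}}\big(\varphi(|Du|)+\varphi(|Dv|)\big)^{1+\delta_g}dx\le c\Big(\fint_{B_r}\varphi(|Du|)\,dx\Big)^{1+\delta_g}.
\]
\end{lemma}

Set $f_0(z):=f(x_0,(u)_{B_{r/2}},z)$ and $\kappa:=\min\{\gamma,\alpha\delta_g/(1+\delta_g)\}$. Under \eqref{deg}, we also fix a unit matrix $\mathsf e$ and set $\psi(t):=f_0(t\mathsf e)$. By \eqref{assf}, $\psi$ satisfies the hypotheses of Proposition \ref{uhl} with uniform constants.

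\begin{lemma}\label{comp}
Let $v$ be as in Lemma \ref{geh}, and write $\Phi=\Phi(x_0,r)$, $\dd=\dd(x_0,r)$. If $g_0=f_0$, then
\begin{equation}\label{c1}
\fint_{B_{r/2}}|\bV-V(Dv)|^2\,dx\le c\,\dd^\kappa\Phi .
\end{equation}
If \eqref{deg} holds and $g_0=\psi(|\cdot|)$, then for every $t>0$
\begin{equation}\label{c2}
\fint_{B_{r/2}}|\bV-V(Dv)|^2\,dx\le c\big(\dd^\kappa+\varrho(t)+(\Phi/\varphi(t))^{\delta_g}\big)\Phi .
\end{equation}
The constants are independent of $u$, $x_0$, $r$ and $t$.
\end{lemma}

\begin{proof}
All averages are over $B_{r/2}$. By \eqref{eqv} and the Euler--Lagrange system of $v$, the left-hand side is at most $c\fint(g_0(Du)-g_0(Dv))\,dx$. By $\omega$-minimality, this is at most
\[
c\,\omega(r)\Phi+c\sum_{w\in\{u,v\}}\fint|f(x,w,Dw)-g_0(Dw)|\,dx .
\]
For $w\in\{u,v\}$, Poincar\'e's inequalities give
\[
\fint|w-(u)_{B_{r/2}}|\,dx\le cr\fint(|Du|+|Dv|)\,dx\le cr(1+\Phi)^{1/s_0}.
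\]
Put $m_w:=\min\{1,r+|w-(u)_{B_{r/2}}|\}$, or $m_w:=r$ if $f=f(x,z)$. H\"older's and Jensen's inequalities and Lemma \ref{geh} yield
\[
\fint|f(x,w,Dw)-f_0(Dw)|\,dx\le c\Big(\fint m_w\,dx\Big)^{\frac{\alpha\delta_g}{1+\delta_g}}\Phi\le c\,\dd^\kappa\Phi ,
\]
which proves \eqref{c1}. For \eqref{c2}, use Lemma \ref{geh} once more, with the pointwise bound
\[
|f_0(z)-\psi(|z|)|\le\varrho(t)\varphi(|z|)+L\varphi(t)^{-\delta_g}\varphi(|z|)^{1+\delta_g}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{frac}}\label{te1}

In \cite{KM1,DF}, $u$ is compared with minimizers on balls of radius $|h|^\beta$ with $\beta<1$, and this causes the loss in the exponent. We use $\omega$-minimality only at the scale $|h|$. The same computation gives an estimate for autonomous minimizers, which is needed in Section \ref{te2}.

\begin{proposition}\label{main}
In the setting of \eqref{res}, let $Q\in\Ma$. Suppose that either {\rm(i)} $Q=0$, or {\rm(ii)} $\omega\equiv\tilde\omega\equiv0$. Put
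\[
\mathcal E:=\int_{B_{2R}}|\bV-V(Q)|^2\,dx,\qquad\mathcal R(r):=\big(\omega(r)+\tilde\omega(r)^2\big)\int_{B_{2R}}\varphi(|Du|)\,dx .
\]
Then $\int_{B_R}|\tau_h\bV|^2\,dx\le c|h|^2R^{-2}\mathcal E+c\,\mathcal R(|h|)$, with $c=c(\data)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to an iteration inequality}. Fix $0<r\le R/2$ and write $\mathcal R=\mathcal R(r)$. For $R\le s\le3R/2$ let
\[
M(s):=\sup_{|h|\le r}\int_{B_s}|\tau_h\bV|^2\,dx\le4\mathcal E .
\]
By Lemma \ref{iter}(a) it suffices to prove, for $R\le s<t\le 3R/2$ and $d:=t-s$, that
\begin{equation}\label{goal}
M(s)\le\tfrac12M(t)+c\,r^2d^{-2}\mathcal E+c\,\mathcal R .
\end{equation}
Let $\delta=\delta(\data)\le1/8$ be a number to be chosen. If $r\ge\delta d$, then \eqref{goal} follows from $M(s)\le4\mathcal E$. We therefore assume $r<\delta d$.

Take $\eta\in C_c^\infty(B_{s+d/2})$ with $0\le\eta\le1$, $\eta=1$ on $B_s$ and $d|D\eta|+d^2|D^2\eta|\le c$. Fix $|h|\le r$, and write
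\[
w:=u-Qx,\qquad z_\lambda(x):=Du(x+\lambda h),\qquad\mathbf A(x):=\partial g(x,Du(x)).
\]
Then $\tau_hw=\int_0^1(z_\lambda-Q)h\,d\lambda$.

\smallskip
\emph{Step 2: testing}. Let $\phi(x):=(\eta\tau_hw)(x)-(\eta\tau_hw)(x-h)$, so that
\[
J:=\int\tau_h\mathbf A\cdot D(\eta\tau_hw)\,dx=-\int\mathbf A\cdot D\phi\,dx .
\]
In case (ii) we have $J=0$. In case (i) we write
\[
\phi(x)=\eta(x)\int_0^1(z_\lambda-z_{\lambda-1})h\,d\lambda+(\eta(x)-\eta(x-h))\int_0^1z_{\lambda-1}h\,d\lambda .
\]
From this formula, and from the product rule applied to the definition of $\phi$, we get
\[
|D\phi|+\frac{|\phi|}r\le c\Big(|z_1-z_0|+|z_{-1}-z_0|+\int_{-1}^1|z_\lambda-z_0|\,d\lambda+\frac rd|z_0|\Big).
\]
The $2r$-neighbourhood of the support of $\phi$ lies in $B_t$. Moreover, $\varphi_{|z_0|}(|z_\lambda-z_0|)\sim|\tau_{\lambda h}\bV|^2$ and $\varphi_{|z_0|}(r|z_0|/d)\sim r^2d^{-2}|\bV|^2$. Hence Lemma \ref{EL} and Jensen's inequality give
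\begin{equation}\label{J}
|J|\le c\delta^\theta M(t)+c\,r^2d^{-2}\mathcal E+c\delta^{-1}\mathcal R .
\end{equation}

\emph{Step 3: absorption}. Split $\tau_h\mathbf A=a_1+a_2$, where
\[
a_1:=\partial g(x,z_1)-\partial g(x,z_0),\qquad|a_2|\le L\tilde\omega(r)\varphi'(|z_1|).
\]
By \eqref{eqv},
\[
c^{-1}\int_{B_s}|\tau_h\bV|^2dx\le\int\eta\,a_1\cdot(z_1-z_0)\,dx=J-J_1-J_2,
\]
with $J_1:=\int a_1\cdot(\tau_hw\otimes D\eta)\,dx$ and $J_2:=\int a_2\cdot D(\eta\tau_hw)\,dx$.

In case (ii), $J_2=0$. In case (i), $\mathcal E\sim\int_{B_{2R}}\varphi(|Du|)\,dx$, so \eqref{prod} and \eqref{shift} give
\[
|J_2|\le c\,\tilde\omega(r)\big((M(t)\mathcal E)^{1/2}+rd^{-1}\mathcal E\big)\le\delta M(t)+c\,r^2d^{-2}\mathcal E+c\delta^{-1}\mathcal R .
\]
For $J_1$, apply Lemma \ref{alg} with $g_0=g(x,\cdot)$ and $z=z_\lambda$; in both cases $\Theta$ is independent of $x$. Integrating in $x$ and $\lambda$, we obtain
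\[
|J_1|\le c\,\frac rd\big((M(t)\mathcal E)^{1/2}+M(t)\big)+\Big|\int\tau_h[\Theta(Du)]\cdot(Qh\otimes D\eta)\,dx\Big| .
\]
Moving the difference onto $D\eta$ bounds the last term by $c\,r^2d^{-2}\mathcal E$. Since $r<\delta d$, it follows that $|J_1|\le c\delta M(t)+c\delta^{-1}r^2d^{-2}\mathcal E$. Together with \eqref{J}, these bounds give \eqref{goal} once $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frac}]
Case (i) is \eqref{res}. The regularity statements follow from the characterization of Sobolev spaces by differences and the fractional Sobolev embedding.

For optimality we use the observation that $C^{1,\sigma}$ maps are $\omega$-minimizers, compare \cite{DGG}. Let $\sigma<1$, $\Omega=(-4,4)^n$ and
\[
W(t):=2+(2^\sigma-1)\sum_{k\ge1}2^{-k\sigma}\cos(2^kt),\qquad u(x):=\Big(\int_0^{x_1}W\,dt,0,\dots,0\Big).
\]
The Weierstrass function $W$ is $\sigma$-H\"older continuous and takes values in $[1,3]$. Its Fourier coefficients show that $W(x_1)\notin W^{\sigma,2}_{\rm loc}(\Omega)$. By \eqref{eqv}, the same holds for $V(Du)$.

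If $\sigma=\gamma/2$, take $g=\varphi(|z|)$. Taylor's formula at $(Du)_{B_r}$ and Jensen's inequality show that, for every competitor $w$,
\[
\fint_{B_r}\varphi(|Du|)\,dx\le(1+cr^{2\sigma})\varphi(|(Du)_{B_r}|)\le(1+cr^\gamma)\fint_{B_r}\varphi(|Dw|)\,dx .
\]
If $\sigma=\alpha$, take $g=\varphi(|z|)/\varphi'(W(x_1))$. Then $\partial g(x,Du)$ is constant, so $u$ is a minimizer.
\end{proof}

Case (ii) has the following consequence. Related estimates appear in \cite{DE,DK,DSV}.

\begin{corollary}\label{w1q}
Let $g_0$ satisfy \eqref{g0}, let $v$ minimize $\int_{B_R}g_0(Dw)\,dx$ for its boundary values, and put $\bW:=V(Dv)$. There are $q>2$ and $c$, depending on $\data$, such that
\[
\Big(\fint_{B_{R/2}}|D\bW|^q\,dx\Big)^{2/q}\le cR^{-2}\Osc(\bW;B_R).
\]
\end{corollary}

\begin{proof}
By scaling, let $R=1$. For any ball $B_{2\rho}\Subset B_1$, apply case (ii) with $V(Q)=(\bW)_{B_{2\rho}}$ and let $h\to0$. With the Sobolev--Poincar\'e inequality, this gives
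\[
\fint_{B_\rho}|D\bW|^2dx\le c\rho^{-2}\Osc(\bW;B_{2\rho})\le c\Big(\fint_{B_{2\rho}}|D\bW|^{\frac{2n}{n+2}}dx\Big)^{\frac{n+2}n}.
\]
Gehring's lemma \cite[Chapter 6]{G} and a finite covering of $B_{1/2}$ conclude the proof.
\end{proof}

\section{Proof of Theorem \ref{reg}}\label{te2}

Steps 1--3 establish two regularity criteria. They follow the usual alternative between nondegenerate and degenerate scales, see \cite{DM,DLSV,CO}. The new point is Step 4. At a singular point the excess stays comparable to the energy, so a comparison error that is merely small can be absorbed at each scale. Counting singular balls scale by scale is related to the porosity argument of \cite{KM3}. Constants in this section may depend on all the structural assumptions, and all radii are at most $1$.

\smallskip
\emph{Step 1: linearization}. Let $g_0=f(x_0,v_0,\cdot)$ for some $(x_0,v_0)$, and let $v$ and $\bW$ be as in Corollary \ref{w1q}. We claim that there is $c_*$ with the following property: for every $\tau\in(0,1/4]$ there is $\eps>0$ such that
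\begin{equation}\label{lin}
\Osc(\bW;B_R)\le\eps\big(\varphi(\mu)+|(\bW)_{B_R}|^2\big)\ \Longrightarrow\ \Osc(\bW;B_{\tau R})\le c_*\tau^2\Osc(\bW;B_R).
\end{equation}
Take $R=1$ and suppose that \eqref{lin} fails for $g_k,v_k$ with $\eps=1/k$. Define
\[
E_k:=\Osc(\bW_k;B_1),\quad V(Q_k):=(\bW_k)_{B_1},\quad\ell_k:=\mu+|Q_k|,\quad a_k:=\varphi''(\ell_k),
\]
and $\lambda_k:=(E_k/a_k)^{1/2}$. Then $E_k,\ell_k>0$ and $\lambda_k/\ell_k\to0$. Let $0\le\chi\le1$ be a Lipschitz function equal to $1$ on $[0,1/8]$ and to $0$ on $[1/5,\infty)$. Put
\begin{gather*}
G_k:=\frac{\bW_k-V(Q_k)}{E_k^{1/2}},\qquad Y_k:=\frac{Dv_k-Q_k}{\lambda_k},\qquad Z_k:=\chi\Big(\frac{\lambda_k|Y_k|}{\ell_k}\Big)Y_k,\\
X_k:=\frac{\partial g_k(Dv_k)-\partial g_k(Q_k)}{a_k\lambda_k}.
\end{gather*}
By Corollary \ref{w1q}, $G_k$ is bounded in $W^{1,2}(B_{1/2})$. By \eqref{eqv},
\begin{equation}\label{bilip}
|V(z_1)-V(z_0)|\sim a_k^{1/2}|z_1-z_0|\qquad\text{if }|z_0-Q_k|,\,|z_1-Q_k|\le\ell_k/4 .
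\end{equation}
Hence $Z_k$ is a Lipschitz function of $G_k$, vanishing at $0$, with a uniform Lipschitz constant. Along a subsequence, $G_k\to G$ and $Z_k\to Z$ in $L^2(B_{1/2})$ and almost everywhere. Also $\mathbb A_k:=\partial^2g_k(Q_k)/a_k\to\mathbb A$, with $c^{-1}\mathrm{Id}\le\mathbb A\le c\,\mathrm{Id}$.

On $F_k:=\{|Dv_k-Q_k|>\ell_k/8\}$ we have $E_k|G_k|^2\sim\varphi(|Dv_k-Q_k|)$. Therefore, on $F_k$,
\[
|G_k|\ge c^{-1}\ell_k/\lambda_k,\qquad|X_k|+|Y_k|\le c(\lambda_k/\ell_k)|G_k|^2 .
\]
Outside $F_k$ we have $Y_k=Z_k$, and \eqref{assf} gives $|X_k-\mathbb A_kZ_k|\le c(\lambda_k/\ell_k)^\vartheta|Z_k|^{1+\vartheta}$. It follows that $Y_k\to Z$ and $X_k\to\mathbb AZ$ in $L^1(B_{1/2})$. Thus $Z$ is a gradient and $\dv(\mathbb AZ)=0$, so $|DZ|\le c$ in $B_{1/4}$ by linear theory.

Almost every point lies in only finitely many $F_k$. Hence \eqref{bilip} gives $|G(x)-G(y)|\le c|Z(x)-Z(y)|$ almost everywhere. So $\Osc(G;B_\tau)\le c\tau^2$, which is a contradiction if $c_*>c$.

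\smallskip
\emph{Step 2: the nondegenerate criterion}. We show that there are $\eps_1,\beta>0$ such that, for $B_r(x)\Subset\Omega$, the conditions
\begin{equation}\label{cr1}
E(x,r)\le\eps_1\Phi(x,r),\qquad\dd(x,r)\le\eps_1
\end{equation}
imply
\begin{equation}\label{dec}
E(x,\rho)\le c(\rho/r)^\beta\Phi(x,r)\qquad\text{for }0<\rho\le r .
\end{equation}
We omit $x$ and may assume $\Phi(r)>0$. Let $\tau\le1/8$, and suppose that $E(r)\le\eps\Phi(r)$ and $\dd(r)^\kappa\le\eps$. With $v$ as in \eqref{c1} and $\bW=V(Dv)$,
\[
\Osc(\bW;B_{r/2})+|(\bW)_{B_{r/2}}-(\bV)_{B_r}|^2\le cE(r)+c\,\dd(r)^\kappa\Phi(r)\le c\eps\Phi(r).
\]
Since $\Phi(r)=\varphi(\mu)+|(\bV)_{B_r}|^2+E(r)$, we can apply \eqref{lin} on $B_{r/2}$ if $\eps=\eps(\tau)$ is small. Combining it with \eqref{c1}, we obtain, for some $c_1\ge1$ independent of $\tau$,
\[
E(\tau r)\le c_1\tau^2E(r)+c_1\tau^{-n}\dd(r)^\kappa\Phi(r).
\]
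The triangle inequality in $L^2$ also gives
\begin{equation}\label{drift}
|\Phi(\tau r)^{1/2}-\Phi(r)^{1/2}|\le2\tau^{-n/2}E(r)^{1/2}.
\end{equation}
Fix $\tau$ with $4c_1\tau^2\le1$ and $(2\tau)^\kappa\le1/4$. Then reduce $\eps$ so that \eqref{drift} forces $1/2\le\Phi(\tau r)/\Phi(r)\le2$; in particular $\dd(\tau r)\le2\tau\dd(r)$. For
\[
X(r):=E(r)/\Phi(r)+8c_1\tau^{-n}\dd(r)^\kappa
\]
we conclude that $X(r)\le\eps$ implies $X(\tau r)\le X(r)/2$. Hence \eqref{cr1} with $\eps_1$ small gives $X(\tau^kr)\le2^{-k}\eps$ for all $k$. Then \eqref{drift} gives $\Phi(\tau^kr)\le c\Phi(r)$, and \eqref{dec} follows.

\smallskip
\emph{Step 3: the degenerate criterion}. Assume \eqref{deg}. We show that, after reducing $\beta$, \eqref{dec} also holds when
\begin{equation}\label{cr2}
r\le\eps_2,\qquad\Phi(x,r)\le\eps_2 ,
\end{equation}
for a suitable $\eps_2\in(0,1)$. Under \eqref{cr2}, Proposition \ref{uhl} and \eqref{c2} give, for $\tau\le1/4$ and $t>0$,
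\[
E(\tau r)\le c\Big(\tau^{\tilde\nu}+\tau^{-n}\big(\eps_2^\kappa+\varrho(t)+(\eps_2/\varphi(t))^{\delta_g}\big)\Big)\Phi(r).
\]
Choose $\tau$, then $t$, then $\eps_2$, so that \eqref{cr2} implies $E(\tau r)\le\frac12\eps_1\Phi(r)$ and $\dd(\tau r)\le\eps_1$.

Let $r_k=\tau^kr$, and let $k_0\in[1,\infty]$ be the first index with $\Phi(r_{k})>\frac12\Phi(r_{k-1})$. For $k<k_0$ we have $E(r_k)\le\Phi(r_k)\le2^{-k}\Phi(r)$, and \eqref{cr2} holds at $r_k$. If $k_0<\infty$, then \eqref{cr1} holds at $r_{k_0}$, and $\Phi(r_{k_0})\le c2^{-k_0}\Phi(r)$. Step 2 then covers the radii below $r_{k_0}$. This proves \eqref{dec}.

If the inequalities in \eqref{cr1} or in \eqref{cr2} are strict, they persist for nearby centres. By \eqref{dec} and Campanato's theorem, $\bV$ is then H\"older continuous near $x$, and so is $Du=V^{-1}(\bV)$. Under \eqref{nondeg} we have $\Phi\ge\varphi(1)$. In both cases, therefore,
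\begin{equation}\label{incl}
\Sigma_u\subset S\cup\big\{x:\limsup_{r\to0}\dd(x,r)>0\big\},
\end{equation}
where $S$ is the set of $x\in\Omega$ such that
\[
\lim_{r\to0}\dd(x,r)=0,\qquad\limsup_{r\to0}\Phi(x,r)>0,\qquad E(x,r)\ge\eps_1\Phi(x,r)\ \text{ for all small }r .
\]

\emph{Step 4: counting singular balls}. Let $q$ be as in Corollary \ref{w1q} and fix $2<q'<q$. Let $\tau\le1/8$ be a number to be chosen. Then $S=\bigcup_{l\in\mathbb N}S_l$, where $S_l$ consists of the $x\in S$ with $|x|\le l$, $B_{2/l}(x)\subset\Omega$ and
\[
E(x,r)\ge\eps_1\Phi(x,r),\qquad\dd(x,r)^\kappa\le\tau^{n+2}\qquad\text{for all }r\le1/l .
\]
For $r\le1/l$ define the finite quantity
\[
\mathcal N(r):=\sup\Big\{\sum_ir^n\Phi(x_i,r)^{q/2}:\ \{x_i\}\subset S_l\text{ is $r$-separated}\Big\}.
\]
We claim that
\begin{equation}\label{count}
\mathcal N(\tau r)\le c_2\tau^q\mathcal N(r),\qquad\text{with $c_2$ independent of $\tau$, $l$ and $r$.}
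\end{equation}
Let $\{y_j\}\subset S_l$ be $\tau r$-separated, and let $\{x_i\}$ be a maximal $r/8$-separated subset of it. Fix $i$, let $v$ be the map in \eqref{c1} on $B_{r/2}(x_i)$, and put $\bW=V(Dv)$. If $y_j\in B_{r/8}(x_i)$, then $B_{\tau r}(y_j)\subset B_{r/4}(x_i)$. Poincar\'e's inequality and \eqref{c1} give
\[
\eps_1\Phi(y_j,\tau r)\le E(y_j,\tau r)\le c(\tau r)^2\Big(\fint_{B_{\tau r}(y_j)}|D\bW|^q\,dx\Big)^{2/q}+c\tau^2\Phi(x_i,r).
\]
There are at most $c\tau^{-n}$ such balls, and they have bounded overlap. Since $\Osc(\bW;B_{r/2}(x_i))\le c\Phi(x_i,r)$, Corollary \ref{w1q} yields
\begin{align*}
\sum_{y_j\in B_{r/8}(x_i)}(\tau r)^n\Phi(y_j,\tau r)^{q/2}&\le c(\tau r)^q\int_{B_{r/4}(x_i)}|D\bW|^q\,dx+c\tau^qr^n\Phi(x_i,r)^{q/2}\\
&\le c\tau^qr^n\Phi(x_i,r)^{q/2}.
\end{align*}
The set $\{x_i\}$ splits into $c(n)$ subsets that are $r$-separated. Summing over $i$ proves \eqref{count}.

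Now choose $\tau$ with $c_2\tau^q\le\tau^{q'}$, and put $r_k=\tau^k/l$. Then $\mathcal N(r_k)\le C_lr_k^{q'}$. So for each $t>0$, the set $\{x\in S_l:\Phi(x,r_k)\ge t\}$ is covered by at most $C_lt^{-q/2}r_k^{q'-n}$ balls of radius $r_k$. The points lying in infinitely many of these sets thus form a set of dimension at most $n-q'$, which is empty if $q'>n$.

We have $\Phi(x,r)\le\tau^{-n}\Phi(x,r_k)$ for $r_{k+1}\le r\le r_k$. Hence every point of $S_l$ is of this kind for some rational $t>0$. Letting $q'\uparrow q$, we obtain $\dimH S\le n-q$.

\smallskip
\emph{Step 5: conclusion}. If $f=f(x,z)$, the last set in \eqref{incl} is empty. Otherwise, by H\"older's inequality, its points satisfy
\[
\limsup_{r\to0}r^{s_0(1+\delta_g)-n}\int_{B_r(x)}\varphi(|Du|)^{1+\delta_g}\,dy>0 .
\]
By Lemmas \ref{geh} and \ref{iter}(b), its dimension is at most $n-s_0(1+\delta_g)$. Theorem \ref{reg} follows with $\delta_0:=\min\{q-2,\delta_g\}$.\qed

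\begin{remark}
Condition \eqref{deg} was used only in Step 3. If $\mu=0$ and nothing is assumed at the origin, the same bounds hold for the set of $x\in\Sigma_u$ at which $\fint_{B_r(x)}\varphi(|Du|)\,dy$ does not tend to $0$.
\end{remark}

\section{Proof of Theorem \ref{ex}}\label{te3}

We use the principle of \v Sver\'ak and Yan \cite{SY}: one looks for a quadratic null Lagrangian that is positive on differences of values of $Du$. Their map is homogeneous, whereas ours is a sum of rescaled copies of a single compactly supported map. A null Lagrangian has zero integral on such a map, so it must be negative somewhere. We confine the negative part to an outer shell, where it is outweighed by the copy of the previous generation. Until Step 7 we work in $\R^3$, and $B_r$ is centred at the origin.

\smallskip
\emph{Step 1: the Cantor set and a parameter manifold}. Let $d_0:=d-n+3\in(0,1)$. For an integer $m\ge2$ put $\lambda:=m^{-1/d_0}$. Then $m\lambda\to0$ as $m\to\infty$. We assume $m\lambda\le1/100$, and fix $m$ in Step 2. For $j=1,\dots,m$ let
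\[
S_jx:=\lambda(x+12je_1)\quad(x\in\R^3),\qquad T_jt:=\lambda(t+12j)\quad(t\in I:=(-1,1)).
\]
The balls $S_jB_6$ are disjoint and lie in $B_{1/4}$. The intervals $T_jI$ are disjoint and lie in $(0,1/4)$. The attractor $\mathcal C$ of $S_1,\dots,S_m$ is a Cantor set of dimension $\log m/\log(1/\lambda)=d_0$. Set $\mathcal O:=B_4\setminus\bigcup_jS_j\overline{B_1}$.

Consider the $m+1$ separate charts
\[
\cM_0:=\Big(B_1\setminus\bigcup_jS_j\overline{B_4}\Big)\times I,\qquad\cM_j:=\big(B_5\setminus\overline{B_{1/2}}\big)\times I\quad(j=1,\dots,m).
\]
Identify $(x,t)\in\cM_j$ with $(x,T_jt)\in\cM_0$ if $|x|<1$, and with $(S_jx,t)\in\cM_0$ if $|x|>4$. The $2m$ open subsets of $\cM_0$ involved are disjoint, and the gluing maps have closed graphs in $\cM_j\times\cM_0$. The result is therefore a smooth Hausdorff four-manifold $\cM$. We embed it in a Euclidean space and denote the induced distance by $|P-P'|$. The variable $t$ will keep the gradients on different copies apart.

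To $(x,t)\in\cM_0$ we assign the single \emph{atom} $(x,t)$. To $(x,t)\in\cM_j$, $j\ge1$, we assign the two atoms $(S_jx,t)$ and $(x,T_jt)$. The first entry of an atom is its \emph{position}. The atoms of $P\in\cM$ with position in $\mathcal O$ do not depend on the chart. For a symmetric kernel $K\in C_c^\infty(\mathcal O\times\mathcal O)$ we can thus define smooth functions on $\cM\times\cM$ by
\begin{align*}
K^\sharp(P,P')&:=\sum\cos(t-t')\,K(x,x'),\\
\mathcal Q_K(P,P')&:=K^\sharp(P,P)+K^\sharp(P',P')-2K^\sharp(P,P'),
\end{align*}
where the sum runs over the atoms $(x,t)$ of $P$ and $(x',t')$ of $P'$.

Let $\cM_*\subset\cM$ be the union of the compact sets
\[
\Big(\overline{B_{3/4}}\setminus\bigcup_jS_jB_{9/2}\Big)\times[0,\tfrac14]\subset\cM_0,\qquad\big(\overline{B_{9/2}}\setminus B_{3/4}\big)\times[0,\tfrac14]\subset\cM_j\quad(j\ge1).
\]
Fix a compact neighbourhood $\cM'$ of $\cM_*$. Since $\mathcal Q_K$ is symmetric and vanishes on the diagonal, its differential vanishes there too. Hence
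\begin{equation}\label{stab}
|\mathcal Q_K(P,P')|\le C\|K\|_{C^2}|P-P'|^2\qquad\text{on }\cM'\times\cM' .
\end{equation}

\emph{Step 2: a vector field with controlled divergence}. In this step $c,c_1,c_2$ are positive absolute constants. Choose smooth functions $b_0,b_1,\eta$ with values in $[0,1]$ as follows:
\begin{itemize}
\item $b_0\in C_c^\infty(B_6\setminus\bigcup_jS_j\overline{B_2})$ equals $1$ on $B_5\setminus\bigcup_jS_jB_3$;
\item $b_1\in C_c^\infty(B_6\setminus\overline{B_2})$ equals $1$ on $B_5\setminus B_3$;
\item $\eta\in C_c^\infty(B_4)$ equals $1$ on $B_3$, and $|D\eta|\le2$.
\end{itemize}
Put $b:=\lambda^3b_0+\sum_jb_1\circ S_j^{-1}$. For $z\in\R^3$ and $e\in\mathbb S^2$ define
\[
Y_0(z,e):=\frac1{2\pi}\int_{e^\perp}\frac y{|y|^2}\,b(z-y)\,d\mathcal H^2(y).
\]
This is the planar Newtonian field of $b$ on each plane orthogonal to $e$. So $Y_0\cdot e=0$ and $\dv_zY_0=b$. For $\phi\ge0$ we have the identity $\int_{\mathbb S^2}\int_{e^\perp}\phi\,d\mathcal H^2\,de=2\pi\int_{\R^3}\phi(y)|y|^{-1}dy$, which gives
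\begin{equation}\label{small}
\int_{\mathbb S^2}|Y_0(z,e)|\,de\le\int_{\R^3}\frac{b(y)}{|z-y|^2}\,dy\le c\,m\lambda^3\qquad\text{for }|z|\ge3 .
\end{equation}
In $S_jB_2$ the field $Y_0$ is divergence free. Poincar\'e's lemma on the planar sections of this ball gives $Y_0=e\times D_z\psi_j$ there, with
\[
\psi_j(z,e):=\int_0^1\big(Y_0(z-sz^\perp,e)\times e\big)\cdot z^\perp\,ds ,
\]
where $z^\perp$ is the projection of $z-S_j0$ onto $e^\perp$. Take $\chi_j\in C_c^\infty(S_jB_2)$ equal to $1$ on $S_jB_{3/2}$, and let
\[
Y:=\eta Y_0-\sum_je\times D_z(\chi_j\psi_j).
\]
Then $Y\cdot e=0$ and $\dv_zY=\eta b+D\eta\cdot Y_0$. The fields $Y(\cdot,e)$ are supported in a fixed compact subset of $\mathcal O$, and all $z$-derivatives of $Y$ are continuous in $(z,e)$.

Let $\Gamma$ be the standard Gaussian measure on $\R^3$. For $\zeta\in\R^3$ set
\[
W(z,\zeta):=\int\frac{Y(z,\xi/|\xi|)\times\xi}{|\xi|^2}\sin(\xi\cdot\zeta)\,d\Gamma(\xi).
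\]
This field is smooth and odd in $\zeta$, and it is bounded together with its derivatives. As $Y\cdot\xi=0$,
\[
k(z,\zeta):=\dv_z\curl_\zeta W=\int\dv_zY(z,\xi/|\xi|)\cos(\xi\cdot\zeta)\,d\Gamma(\xi).
\]
By the Riemann--Lebesgue lemma, $k(z,\zeta)\to0$ as $|\zeta|\to\infty$, uniformly in $z$.

Put $\Lambda(\zeta,s):=\min\{1,|\zeta|^2+s^2\}$. For $|s|\le2$ we have
\begin{gather*}
\int(1-\cos s\cos(\xi\cdot\zeta))\,d\Gamma(\xi)=1-\exp(-|\zeta|^2/2)\cos s\ge c^{-1}\Lambda(\zeta,s),\\
0\le1-\cos s\cos(\xi\cdot\zeta)\le2(1+|\xi|^2)\Lambda(\zeta,s).
\end{gather*}
We apply the first line to the term $\eta b$, and the second, with \eqref{small}, to the term $D\eta\cdot Y_0$. This gives
\begin{equation}\label{kk}
k(z,0)\ge\beta(z),\qquad2\big(k(z,0)-k(z,\zeta)\cos s\big)\ge\beta(z)\Lambda(\zeta,s),
\end{equation}
where $\beta:=c_1\eta b-c_2m\lambda^3\mathbf 1_{\{|z|\ge3\}}$. We now fix $m$ so large that $c_2m\lambda\le c_1/2$. Then
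\begin{equation}\label{beta}
\begin{cases}
\beta\ge0\ \text{ in }B_3,&\beta\ge c_1\lambda^3\ \text{ in }B_3\setminus\bigcup_jS_jB_3,\\
\beta\ge-c_1\lambda^2/2\ \text{ everywhere},&\beta\ge c_1\ \text{ in each }S_j(B_5\setminus B_3).
\end{cases}
\end{equation}

\emph{Step 3: a kernel concentrated near the diagonal}. For $x,x'\in\R^3$ write $z=(x+x')/2$ and $h=x-x'$. Let $\chi\in C_c^\infty(B_{1/4})$ be even and equal to $1$ on some ball $B_{h_0}$. For $\eps\in(0,1)$ put
\[
H_\eps(x,x'):=\eps\chi(h)W(z,h/\eps).
\]
We take the support of $\chi$ so small that $H_\eps\in C_c^\infty(\mathcal O\times\mathcal O,\R^3)$ for all $\eps$. Note that $H_\eps(x',x)=-H_\eps(x,x')$. Since $D_x\times D_{x'}=-D_z\times D_h$, the kernel
\begin{equation}\label{K}
K_\eps:=-(D_x\times D_{x'})\cdot H_\eps=\chi(h)k(z,h/\eps)+\eps\dv_z\big(D\chi(h)\times W(z,h/\eps)\big)
\end{equation}
is symmetric. It equals $k(z,h/\eps)$ for $|h|<h_0$ and vanishes for $|h|\ge1/4$. As $\eps\to0$, it tends to $0$ uniformly on $\{|h|\ge\delta\}$ for each $\delta>0$.

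Define
\[
q_\eps(x,x',s):=k(x,0)+k(x',0)-2K_\eps(x,x')\cos s .
\]
Taylor's formula for $k(\cdot,0)$ and \eqref{kk} give, with $C$ independent of $\eps$,
\begin{equation}\label{q}
q_\eps(x,x',s)\ge\beta(z)\Lambda(h/\eps,s)-C|h|^2\qquad\text{for }|h|<h_0,\ |s|\le2 .
\end{equation}

\emph{Step 4: positivity}. We claim that, for some $\eps>0$,
\begin{equation}\label{pos}
\mathcal Q_{K_\eps}(P,P')\ge\eps|P-P'|^2\qquad\text{on }\cM'\times\cM' .
\end{equation}
Positions in $B_{1/4}$ do not interact through $K_\eps$ with positions outside $B_{1/2}$. So for $P=(x,t)$, the value $K_\eps^\sharp(P,P)$ equals $k(x,0)$ in $\cM_0$ and $k(S_jx,0)+k(x,0)$ in $\cM_j$. It is independent of $\eps$, and it is positive by \eqref{kk} and \eqref{beta}. Similarly, let $P=(x,t)$ and $P'=(x',t')$ lie in the same chart, and put $s=t-t'$. Then
\[
\mathcal Q_{K_\eps}(P,P')=\begin{cases}q_\eps(x,x',s)&\text{in }\cM_0,\\ q_\eps(S_jx,S_jx',s)+q_\eps(x,x',\lambda s)&\text{in }\cM_j .\end{cases}
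\]
Both $\Lambda(\lambda\zeta,s)$ and $\Lambda(\zeta,\lambda s)$ lie between $\lambda^2\Lambda(\zeta,s)$ and $\Lambda(\zeta,s)$. By \eqref{beta}, therefore,
\[
\beta(S_jz)\Lambda(\lambda\zeta,s)+\beta(z)\Lambda(\zeta,\lambda s)\ge\begin{cases}c_1\lambda^5\Lambda(\zeta,s)&\text{if }1/2<|z|<3,\\ \frac12c_1\lambda^2\Lambda(\zeta,s)&\text{if }3\le|z|<5 .\end{cases}
\]
Also $|h|^2\le\max\{\eps^2,|h|^2\}\Lambda(h/\eps,s)$. Hence \eqref{q} yields, in every chart,
\begin{equation}\label{near}
\mathcal Q_{K_\eps}(P,P')\ge\tfrac12c_1\lambda^5\Lambda(h/\eps,s),
\end{equation}
provided that $\eps$ and $|h|$ are small and $(z,t)$ belongs to the chart.

Suppose that \eqref{pos} fails at $(P_\eps,P'_\eps)$ along a sequence $\eps\to0$. We may assume that $P_\eps\to P$ and $P'_\eps\to P'$. There are three cases.

(a) \emph{$P$ and $P'$ lie in a common chart, with $x=x'$.} Then \eqref{near} applies to $(P_\eps,P'_\eps)$ for small $\eps$. Its right-hand side is at least a fixed positive multiple of $|P_\eps-P'_\eps|^2$, a contradiction.

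(b) \emph{For some choice of charts, no atom of $P$ has the same position as an atom of $P'$.} Then $K^\sharp_\eps(P_\eps,P'_\eps)\to0$. So $\mathcal Q_{K_\eps}(P_\eps,P'_\eps)$ has a positive limit, a contradiction.

(c) \emph{Neither {\rm(a)} nor {\rm(b)} holds.} Then no chart contains both points. By symmetry we may assume $P\notin\cM_0$, that is, $P=(x,t)\in\cM_j$ with $1\le|x|\le4$. Neither $x$ nor $S_jx$ is the position of a point of $\cM_0$. As (b) fails, we must have $P'=(x,t')\in\cM_i$, with the same $x$ and with $i\ne0,j$. Thus
\[
\mathcal Q_{K_\eps}(P_\eps,P'_\eps)=k(S_jx,0)+k(S_ix,0)+q_\eps(x_\eps,x'_\eps,s_\eps)+o(1),
\]
where $s_\eps\to\bar s:=T_jt-T_it'\ne0$. By \eqref{kk}, \eqref{beta} and \eqref{q}, the lower limit is at least $c_1\lambda^3\bar s^2$ if $|x|<3$, and at least $2c_1-c_1\lambda^2/2$ if $|x|\ge3$. This is again a contradiction, and \eqref{pos} is proved.

\smallskip
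\emph{Step 5: the null Lagrangian and the integrand}. Fix $\eps$ as in \eqref{pos}. Finite sums of products of functions in $C_c^\infty(\mathcal O)$ are dense in $C_c^\infty(\mathcal O\times\mathcal O)$. By antisymmetry, $-H_\eps$ is therefore a $C^4$-limit of fields
\[
\sum_{i=1}^{N_0}\big(\phi_i(x)\tilde\phi_i(x')-\tilde\phi_i(x)\phi_i(x')\big)\mathbf a_i,\qquad\phi_i,\tilde\phi_i\in C_c^\infty(\mathcal O),\quad\mathbf a_i\in\R^3 .
\]
By \eqref{K}, $K_\eps$ is the $C^2$-limit of the corresponding kernels
\[
K(x,x')=\sum_{i=1}^{N_0}\mathbf a_i\cdot\big(D\phi_i(x)\times D\tilde\phi_i(x')+D\phi_i(x')\times D\tilde\phi_i(x)\big)=:\mathcal L_0(DU(x),DU(x')).
\]
Here $U:=(\phi_i,\tilde\phi_i)_{i}\in C_c^\infty(\mathcal O,\R^{2N_0})$. The bilinear form $\mathcal L_0$ is symmetric, and its quadratic form is a linear combination of $2\times2$ minors. By \eqref{stab} and \eqref{pos}, we can fix such a $K$ with $\mathcal Q_K(P,P')\ge\frac\eps2|P-P'|^2$ on $\cM'\times\cM'$.

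Let $N:=4N_0$, identify $\R^N$ with $\mathbb C^{2N_0}$, and define
\[
\mathcal L(Z):=\mathcal L_0(\operatorname{Re}Z,\operatorname{Re}Z)+\mathcal L_0(\operatorname{Im}Z,\operatorname{Im}Z),\qquad F(P):=\sum_{\text{atoms }(x,t)\text{ of }P}e^{\mathrm it}DU(x).
\]
The form $\mathcal L$ is again a combination of $2\times2$ minors, so $\dv\partial\mathcal L(Dw)=0$ for every Lipschitz map $w$. The map $F\colon\cM\to\R^{N\times3}$ is smooth, and
\begin{equation}\label{sec}
\mathcal L(F(P)-F(P'))=\mathcal Q_K(P,P')\ge\tfrac\eps2|P-P'|^2\qquad\text{on }\cM'\times\cM' .
\end{equation}
Consequently $F$ embeds the interior of $\cM'$ as a submanifold $\mathcal S$, and $\mathcal L$ is positive definite on the tangent spaces of $\mathcal S$.

Let $\mathcal K:=F(\cM_*)\subset\mathcal S$. The function $g_1:=\mathcal L+M\dist(\cdot,\mathcal S)^2$ is smooth near $\mathcal K$, and for large $M$ its Hessian is positive definite on $\mathcal K$. On $\mathcal K$ we have $g_1=\mathcal L$ and $\partial g_1=\partial\mathcal L$. Hence, for distinct $Z,Z'\in\mathcal K$,
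\[
g_1(Z')-g_1(Z)-\partial g_1(Z)\cdot(Z'-Z)=\mathcal L(Z'-Z)>0 .
\]
Lemma \ref{ext} gives a smooth $g$ with $\nu\,\mathrm{Id}\le\partial^2g\le L\,\mathrm{Id}$ and $\partial g=\partial\mathcal L$ on $\mathcal K$.

\smallskip
\emph{Step 6: the minimizer}. For a word $\mathsf w=j_1\dots j_l$ of length $|\mathsf w|=l\ge0$, let $S_{\mathsf w}:=S_{j_1}\circ\dots\circ S_{j_l}$. Define $t_{\mathsf w}\in[0,1/4]$ by $t_\emptyset:=0$ and $t_{\mathsf wj}:=T_jt_{\mathsf w}$. Set
\[
u(x):=\sum_{\mathsf w}\lambda^{|\mathsf w|}e^{\mathrm it_{\mathsf w}}U(S_{\mathsf w}^{-1}x),\qquad x\in B_{3/4}.
\]
Each $x\in B_{3/4}\setminus\mathcal C$ can be written as $x=S_{\mathsf w}y$ with $y\in B_{3/4}\setminus\bigcup_jS_jB_{3/4}$. As $U$ is supported in $\mathcal O$, only the term $\mathsf w$ and at most one term $\mathsf wj$ can be nonzero near $x$. If $y\notin\bigcup_jS_jB_{9/2}$, then
\[
Du(x)=e^{\mathrm it_{\mathsf w}}DU(y)=F(y,t_{\mathsf w})\quad\text{in the chart }\cM_0 .
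\]
Otherwise $y=S_jy'$ with $3/4\le|y'|<9/2$, and
\[
Du(x)=e^{\mathrm it_{\mathsf w}}DU(S_jy')+e^{\mathrm iT_jt_{\mathsf w}}DU(y')=F(y',t_{\mathsf w})\quad\text{in the chart }\cM_j .
\]
The series converges uniformly, and the gradients of its partial sums are bounded by $2\|DU\|_\infty$. So $u$ is Lipschitz, it is smooth off the null set $\mathcal C$, and $Du\in\mathcal K$ there. It follows that
\[
\dv\partial g(Du)=\dv\partial\mathcal L(Du)=0\quad\text{in }B_{3/4},
\]
and $u$ is a minimizer by convexity.

On $S_{\mathsf w}(B_{3/4}\setminus\overline{B_{1/4}})$ we have $Du=e^{\mathrm it_{\mathsf w}}DU\circ S_{\mathsf w}^{-1}$. By \eqref{sec}, $DU=F(\cdot,0)$ is injective on $B_{3/4}\setminus\overline{B_{1/4}}$. Hence the essential oscillation of $Du$ on $S_{\mathsf w}B_{3/4}$ has a positive lower bound independent of $\mathsf w$. So $Du$ is discontinuous at every point of $\mathcal C$, and $\Sigma_u=\mathcal C$.

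\smallskip
\emph{Step 7: higher dimensions and general growth}. For $n>3$, let $\Omega=B_{3/4}\times(-1,1)^{n-3}$ and extend $u$ as a function of the first three variables. Add to $g$ the squared norm of the last $n-3$ columns of the gradient. The singular set is then $\mathcal C\times(-1,1)^{n-3}$, which has dimension $d$. This proves the first statement.

Now let $\varphi$ satisfy \eqref{phi}. Subtracting an affine function, we may assume $0\le g(z)\le C|z|^2$. Fix $z_0\in\Ma$ with $|z_0|=1$, and let $\ell$ be the tangent affine function of $f_1:=\varphi(|\cdot|)$ at $z_0$. For $\kappa,\delta>0$ put
\[
f_2(z):=\ell(z)+\kappa+\kappa\delta^2g((z-z_0)/\delta).
\]
For $|z-z_0|\le1/2$ we have $f_1-\ell\sim|z-z_0|^2$ and $\kappa\le f_2-\ell\le(1+C)\kappa$. Fix $\kappa$ so small that $f_2\le f_1-\kappa$ for $1/4\le|z-z_0|\le1/2$. On some ball $\mathcal B$ around $z_0$, independent of $\delta$, we have $f_2\ge f_1+\kappa/2$. Fix $\delta$ so that $z_0+\delta Du\in\mathcal B$ almost everywhere.

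Take a smooth convex function $\mathsf m$ with $\mathsf m(t)=|t|$ for $|t|\ge\kappa/2$. Define
\[
f:=\tfrac12\big(f_1+f_2+\mathsf m(f_1-f_2)\big)\ \text{ for }|z-z_0|\le1/2,\qquad f:=f_1\ \text{ elsewhere}.
\]
Then $f-f_1$ is nonnegative, of class $C^{2,\vartheta}$, and compactly supported away from $0$. Also $\partial^2f$ dominates a convex combination of $\partial^2f_1$ and $\partial^2f_2$. Thus $f$ satisfies \eqref{assf} and \eqref{deg} for suitable $\nu,L$. Since $f=f_2$ on $\mathcal B$, the map $\tilde u:=z_0x+\delta u$ satisfies
\[
\dv\partial f(D\tilde u)=\kappa\delta\dv\partial g(Du)=0 .
\]
So $\tilde u$ is a minimizer, and $\Sigma_{\tilde u}=\Sigma_u$.\qed

\end{document}
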